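\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\F}{\mathbf F_q}
\newcommand{\FF}{\mathbb F}
\newcommand{\kk}{\overline{k}}
\newcommand{\Ser}{\mathcal F}
\newcommand{\Pol}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}
\newtheorem{lem}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\begin{document}
\title{A Siegel--Shidlovskii Theorem for $\F$-Linear Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove function field counterparts of the Siegel--Shidlovskii theorem and
of its refinement by Beukers. They concern systems of $\F$-linear differential
equations with polynomial coefficients and integer exponents at the origin,
and they hold at all places, finite as well as infinite. If no two slopes of a
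solution differ by a factor which is a power of the characteristic, then every
algebraic relation between its values at a non-zero algebraic point comes from
a relation between the functions. Without this assumption the statement can
fail, but the relations between the values are still generated by additive
ones, and the transcendence degree does not depend on the place.
\end{abstract}

\section{INTRODUCTION}

Let $k=\F(x)$, where $q$ is a power of a prime $p$, and let $\kk$ be an
algebraic closure of $k$. Many special functions of function field arithmetic
are $\F$-linear series $u(z)=\sum a_nz^{q^n}$ with $a_n\in\kk$. Among them are
the exponentials of Drinfeld modules, Carlitz's Bessel functions, and Thakur's
hypergeometric functions \cite{T}. They satisfy equations built from the
operators
$$
\tau u=u^q,\qquad (\Delta u)(z)=u(xz)-xu(z).
$$
Kochubei \cite{K1,K2} proposed to treat such equations as ordinary differential
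equations, with $d=\tau^{-1}\Delta$ as the derivative, and began their local
theory.

Over $\mathbb C$, the main arithmetic application of linear differential
equations is the Siegel--Shidlovskii theorem. In the form given by Beukers
\cite{Be}, it says that for a vector of $E$-functions solving a linear system,
every algebraic relation between the values at a non-zero, non-singular
algebraic point is a specialization of a functional relation. Here we prove a
theorem of this kind for the systems
\begin{equation}\label{sys}
\Delta y=P(\tau)y+f,\qquad y=(y_1,\ldots,y_r).
\end{equation}
In (\ref{sys}), $P$ is a matrix polynomial over $\kk$, $f$ is a vector of
$\F$-linear polynomials over $\kk$, and we always assume that the eigenvalues
of $P(0)$ have the form $[i]=x^{q^i}-x$, $i\in\mathbf Z$. Since
$\Delta z^{q^i}=[i]z^{q^i}$, this means that the exponents at the origin are
integers. All regular systems of \cite{K1} with polynomial data over $\kk$ are
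included: for them $P(0)=0$.

Transcendence results for such functions go back to Wade \cite{W}, and Yu's
theorem \cite{Y} controls linear relations for logarithms on $t$-modules. The
closest earlier result on algebraic independence is Thiery's
Lindemann--Weierstrass theorem \cite{Th}. It gives the full transcendence
degree at the infinite place for Drinfeld modules with complex multiplication.
Values of Bessel and hypergeometric functions were studied by Denis \cite{D1},
by Thakur, Wen, Yao and Zhao \cite{TWYZ}, and by Harada \cite{Ha}. The theory of
Anderson, Brownawell and Papanikolas \cite{ABP,Pa} determines the relations
between periods of $t$-motives over $\kk$. It does not apply directly to our
values, which are \emph{coefficients} of the associated Frobenius equations.
Recent functional results of Ax--Schanuel type for Drinfeld modules are
discussed in \cite{Kow}, including a preprint of Todorov that we have not seen.

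We attach to a solution of (\ref{sys}) finitely many positive numbers, its
slopes, which can be found among the slopes of Newton polygons of scalar
equations. A resonance occurs when the ratio of two slopes is $p^j$, $j\ge1$.
In the absence of resonances we obtain the full analogue of Beukers' theorem
(Theorem 2). It goes beyond its classical model in two ways. No condition like
Siegel's is imposed on the heights of the coefficients. Also, the theorem holds
at the finite places, which form the setting of \cite{K1}; over $\mathbb Q_p$
even the Lindemann--Weierstrass theorem is, as far as we know, open.

Resonances can produce relations that do not lift. We show that in all cases
the Zariski closure of the vector of values is a coset of an algebraic group,
and that this group is the same for all places (Theorem 3). This covers the
exponential of every Anderson $t$-module over $\kk$, uniformizable or not.
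Non-integer exponents, and solutions that are not entire at the infinite
places, are not treated.

The proof compares the dimensions of two spaces of polynomials. One consists of
polynomials in generating functions of Anderson's type \cite{A}, the other of
special values of their Frobenius twists. Twisting is used as in Mahler's method
and in \cite{ABP,D2}. The approximating varieties are suggested by Philippon's
criterion \cite{Ph}. Lemma 2 is modelled on arguments of Ostrowski, Kolchin and
Kubota \cite{Ku}, and the replacement of $x$ by $x^{p^h}$ does the work of
Maurischat's prolongations \cite{M}.

\section{ALGEBRAIC PROPERTIES}

Denote by $\FF$ the algebraic closure of $\F$ in $\kk$. A \emph{place} is a
non-trivial valuation $\ord$ on $\kk$. It is infinite if $\ord x<0$, and finite
otherwise. Values of series are taken in the corresponding completion, and
discs of convergence are always open.

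Let $\Ser$ be the space of formal series $\sum_{n\ge0}a_nz^{q^n}$ over $\kk$,
and $\Pol$ the subspace of polynomials. Both are modules over the principal
ideal ring $\kk\{\tau\}$, in which $\tau c=c^q\tau$. For
$\rho\in\mathbf Z[1/p]$ put $(t^\rho u)(z)=u(x^\rho z)$. These operators
commute with $\kk\{\tau\}$, and $\Delta=t-x$. For $h\ge 0$ we write
$$
T=t^{p^h},\qquad \eta=x^{p^h},\qquad \eta_n=\eta^{q^n},
$$
so that $T$ multiplies $a_n$ by $\eta_n$. The image of $M\subset\Ser$ in
$\Ser/\Pol$ is denoted by $\overline M$.

\subsection{\it Modules of Solutions}

A finitely generated $\kk\{\tau\}$-module $M\subset\Ser$ containing $z$ is
called \emph{admissible} if, for some $h$, we have $TM\subset M$ and all
eigenvalues of $T$ on $M/\tau M$ have the form $\eta_i$, $i\in\mathbf Z$. It is
\emph{regular} if moreover $(T-\eta)M\subset\tau M$. One may always increase
$h$, so a sum of admissible modules is admissible.

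The function $z$ and the components of a solution of (\ref{sys}) generate an
admissible module. Conversely, an admissible $M$ lies in
$\sum_{l<p^h}t^lM$, whose generators solve a system (\ref{sys}).

\begin{lem}
Let $M$ be admissible.

(i) There are a regular $M'$ and $c\ge0$ with $\tau^cM\subset M'$,
$\tau^cM'\subset M$.

(ii) The coefficients of any $u\in M$ satisfy $\ord a_n\ge-Cq^n$ at a finite
place. At an infinite place, $\ord a_n\ge cnq^n$ for some $c>0$ and all large $n$.

(iii) $M$ has a $\kk\{\tau\}$-basis of the form $z,e_1,\ldots,e_m$.
\end{lem}

{\it Proof}. (i) Suppose that $T$ has several eigenvalues on $M/\tau M$, and
that $\eta_i$ has the least index. Let $M_1\supset\tau M$ be the preimage of the
sum of the other generalized eigenspaces. Then $M_1/\tau M_1$ is an extension of
$M_1/\tau M$ by $\tau M/\tau M_1$, and the only eigenvalue on the latter space
is $\eta_{i+1}$. After finitely many such steps we reach a $T$-stable submodule
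$M_2\supset\tau^cM$ with a single eigenvalue on $M_2/\tau M_2$.

Let $n$ be the least index for which the coefficient $a_n$ does not vanish
identically on $M_2$. This coefficient is a functional on $M_2/\tau M_2$ with
eigenvalue $\eta_n$. Hence $M'=\tau^{-n}M_2+\Pol\subset\Ser$ has the single
eigenvalue $\eta$. Increasing $h$ removes the nilpotent part of $T-\eta$.

(ii) By (i) we may take $M$ regular. The coefficients $b_n$ of a vector of
generators then satisfy
\begin{equation}\label{rec}
(\eta_n-\eta)b_n=\sum_{j=1}^lA_jb_{n-j}^{q^j}
\end{equation}
with constant matrices $A_j$. Put $r_n=q^{-n}\ord b_n$. At a finite place
$\ord(\eta_n-\eta)$ is bounded for $n\ge1$, because $[n]$ is square-free. Thus
$r_n\ge\min_jr_{n-j}-Cq^{-n}$. At an infinite place
$\ord(\eta_n-\eta)=q^n\ord\eta$, so that
$r_n\ge\min_jr_{n-j}+|\ord\eta|-Cq^{-n}$. Both estimates follow.

(iii) By (ii), elements of $M$ are entire at infinite places. An algebraic
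entire function is a polynomial. Hence $\overline M$ has no
$\kk\{\tau\}$-torsion, and so it is free. $\quad\blacksquare$

\subsection{\it Slopes}

The field $\Lambda=\bigcup_i\kk(t^{1/p^i})$ acts on $\Ser/\Pol$: an element
$\varphi(t)$ multiplies $a_n$ by $\varphi(x^{q^n})$ for large $n$. We have
$\tau\varphi=(\sigma\varphi)\tau$, where $\sigma$ raises constants to the power
$q$ and fixes all $t^\rho$. The operator $\tau$ is bijective on $\Ser/\Pol$.

A \emph{$\tau$-space} is a finite-dimensional vector space $N$, over $\Lambda$
or over some $\kk(t^{p^i})$, $i\in\mathbf Z$, with a $\sigma$-linear bijection
$\tau$. Let $\Phi_n$ be the matrix of $\tau^n$ in a basis, and $\deg\Phi_n$ the
largest degree in $t$ of its entries. By subadditivity there exists the limit
$$
\lambda(N)=\lim_{n\to\infty}n^{-1}\deg\Phi_n .
$$
It does not depend on the basis. It is preserved by extension of scalars, by
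finite restriction of scalars, and by passing to a direct sum of copies of $N$.
This gives the following property.

\medskip
$(*)$ {\it If a simple $\tau$-space $N$ contains a simple $\tau$-space $N'$ over
a smaller field, then $\lambda(N)=\lambda(N')$.}

\medskip\noindent
Indeed, $N$ is a sum of the copies $t^\rho N'$ of $N'$. This settles the case of
a finite extension. If $N$ is a space over $\Lambda$, it is obtained by extension
of scalars from $\kk(t^{1/p^i})N'$ for large $i$, and the latter is a finite
direct sum of copies of $N'$.

Let $M$ be admissible. For $u\in M$ the elements $T^iu$ are dependent over
$\kk\{\tau\}$, so $\kk(T)\overline M$ and $\Lambda\overline M$ are
$\tau$-spaces. The \emph{slopes} of $M$ are the numbers $\lambda(N)$ for simple
$\tau$-subspaces $N\subset\Lambda\overline M$. We call $M$, or a solution
generating it, \emph{non-resonant} if no ratio of two slopes equals $p^j$ with
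$j\ge1$.

If $N'\subset\kk(T)\overline M$ is simple, then $\lambda(N')$ is also a slope.
This follows from $(*)$, since a simple subspace of $\Lambda N'$ contains a copy
of $N'$.

\emph{All slopes are positive.} Indeed, a simple $N\subset\Lambda\overline M$
meets some finite sum of the modules $t^\rho\overline M$ non-trivially. Hence it
contains a non-zero, $T$-stable, finitely generated $\kk\{\tau\}$-module. For a
generator $u\ne0$ of that module, $T^iu$ is a $\kk$-linear combination of the
images of the generators under $\tau^j$, $j\le Ci$. Therefore
$i\le\max_{j\le Ci}\deg\Phi_j+O(1)$, and $\lambda(N)>0$.

Slopes are easy to locate. Suppose that each generator $u$ of $M$ is given with a
non-trivial equation $\mathcal Lu\in\Pol$, where
$\mathcal L=\sum_jp_j(\Delta)\tau^j$. Then for each slope $\lambda$, and one of
these equations,
\begin{equation}\label{newton}
\max_j(\deg p_j+j\lambda)\quad\mbox{is attained at least twice.}
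\end{equation}
To see this, put $\mathcal R=\Lambda\{\tau\}$. A simple subspace of
$\Lambda\overline M$ is isomorphic to $\mathcal R/\mathcal R\mathcal L'$ for a
factor $\mathcal L'$ of some $\mathcal L$. The companion matrix shows that its
slope is the largest solution of (\ref{newton}) for $\mathcal L'$. Finally, Newton
polygons add under multiplication, since $\sigma$ preserves degrees.

\subsection{\it Generating Functions}

In this subsection $M$ is regular and non-resonant, with a basis
$z,e_1,\ldots,e_m$, $m\ge1$. Choose $u_1,\ldots,u_g\in M$ giving a basis of
$N=\kk(T)\overline M$, and let $\Phi\in GL_g(\kk(T))$ be the matrix of $\tau$.

Let $L$ be a finitely generated field extension of $\kk$. Let $\omega:M\to L$ be
a $\kk\{\tau\}$-linear map with $\omega(z)=1$, where $\tau$ acts on $L$ as the
$q$-th power. We extend $\sigma$ to $L((1/T))$ by raising coefficients to the
power $q$, and put $G_u=\sum_{i\ge0}\omega(T^iu)T^{-i-1}$. This series is
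$\kk$-linear in $u$, and
\begin{equation}\label{rules}
G_{\tau u}=\sigma G_u,\qquad G_{Tu}=TG_u-\omega(u),\qquad G_z=\frac1{T-\eta}.
\end{equation}
Clear denominators in the expressions of the $\tau u_i$ through $u_1,\ldots,u_g$
modulo $\Pol$, and apply (\ref{rules}). For $G=(G_{u_1},\ldots,G_{u_g})$ we get
\begin{equation}\label{frob}
\sigma G=\Phi G+V(T,\omega(e_1),\ldots,\omega(e_m)),
\end{equation}
where $V\in\kk(T)[W_1,\ldots,W_m]^g$ does not depend on $L$ or $\omega$.
Accordingly we let $\sigma$ act on $\A=L(T)[X_1,\ldots,X_g]$ by
$\sigma X=\Phi X+V$. Finally, put
$$
M_\omega=\{u\in M:\ \omega(T^iu)\in\kk\mbox{ for all }i\ge0\}\supset\Pol .
$$

\begin{lem}
If $\A$ has an ideal $\mathfrak a\ne0,\A$ with
$\sigma\mathfrak a\subset\mathfrak a$, then $M_\omega\ne\Pol$.
\end{lem}

{\it Proof}. We first find an additive relation. Since $\Phi$ is invertible over
$\kk(T)$, we have $\sigma^n\A=L^{q^n}(T)[X+B_n]$ for some $B_n\in L(T)^g$. The
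ring $\A_0=\bigcap_n\sigma^n\A$ is therefore stable under all Hasse derivatives
in $X$. Also $\A_0\cap L(T)=\kk(T)$, because $\bigcap L^{q^n}=\kk$.

Fix a monomial order refining the degree. Let $F$ be the unique monic element of
$\mathfrak a$ with the least leading monomial, and $\mathfrak a'$ the space of
elements of $\mathfrak a$ of degree at most $\deg F$. The subset
$\sigma^n\mathfrak a'\subset\mathfrak a'$ has the same dimension over
$L^{q^n}(T)$ as $\mathfrak a'$ has over $L(T)$. Leading terms do not change under
translation of $X$, so the two spaces have the same leading monomials. Hence
$F\in\sigma^n\mathfrak a'$ for all $n$, and $\A_0$ contains a polynomial of
positive degree.

Take $Q\in\A_0$ of the least positive degree. Its Hasse derivatives of positive
order lie in $\kk(T)$, so $A=Q-Q(0)$ is an additive polynomial over $\kk(T)$. By
(\ref{frob}), $Q(G)\in\bigcap L^{q^n}((1/T))=\kk((1/T))$. Thus the $\kk(T)$-space
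$\mathcal J$ of additive polynomials $A$ over $\kk(T)$ with
\begin{equation}\label{add}
A(G)\in L(T)+\kk((1/T))
\end{equation}
is non-zero. Let $\tau$ act on additive polynomials by $\sigma$ on the
coefficients and by $X\mapsto\Phi X$. Then (\ref{frob}) gives
$\tau\mathcal J\subset\mathcal J$.

Next we make the relation linear. Identify linear forms with $N$. Additive forms
of degree $p^j$ constitute the $\tau$-space
$N_j=\bigoplus_{l<p^j}T^lN^{p^j}$, where $N^{p^j}=\{\ell^{p^j}:\ell\in N\}$ is a
$\tau$-space over $\kk(T^{p^j})$. A simple subspace of $N_j$ contains a copy of
$(N')^{p^j}$ for a simple $N'\subset N$. By $(*)$, its invariant $\lambda$ is
$p^j$ times a slope of $M$. As $M$ is non-resonant, a simple subspace of
$\mathcal J$ projects non-trivially to only one $N_j$. So $\mathcal J$ contains a
non-zero form $A=\sum_{l<p^j}T^l\ell_l^{p^j}$.

Separating the exponents of $T$ modulo $p^j$ in (\ref{add}), we find
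$\chi_l\in\kk((1/T))$ with $(\ell_l(G)-\chi_l)^{p^j}\in L(T^{p^j})$. Hence
$$
\ell_l(G)-\chi_l\in L^{1/p^j}(T)\cap L((1/T))=L(T),
$$
and $\mathcal J\cap N\ne0$.

Let $\ell$ be a column formed by a basis of $\mathcal J\cap N$, with
$\tau\ell=\Phi'\ell$. Write $\ell(G)=R+\chi$, with $R$ over $L(T)$ and $\chi$
over $\kk((1/T))$. By (\ref{frob}), and since $L(T)\cap\kk((1/T))=\kk(T)$, the
vector $\sigma R-\Phi'R$ has its finite poles in $\kk$. The finite poles of $R$
outside $\kk$ therefore form a finite set stable under the $q$-th power, and this
set must be empty. Multiplying a component of $\ell$ by a suitable polynomial
from $\kk[T]$, we obtain $u\in M\setminus\Pol$ with $G_u\in L[T]+\kk((1/T))$.
This means that $u\in M_\omega$. $\quad\blacksquare$

\medskip
We will also need to control the element just found.

\begin{lem}
There are a finite set $U\subset M$ and a constant $C$ with the following
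property. Let $L$ be the function field of an irreducible variety in
$\mathbb A^m_{\kk}$ of degree at most $\delta$, where $\delta\ge2$, and let the
$\omega(e_i)$ be the coordinate functions. If $M_\omega\ne\Pol$, then
$M_\omega\setminus\Pol$ contains an element
$$
\sum_{u\in U}c_u(T)u,\qquad c_u\in\F[T],\quad \deg c_u\le C\log\delta .
$$
\end{lem}

{\it Proof}. The module $L/\kk$ has no $\kk\{\tau\}$-torsion. Hence the conditions
$\omega(T^iu)\in\kk$, $i\le n$, define a decreasing sequence of saturated
submodules of $M$. It is constant from its first repetition on. By comparison of
ranks, $M_\omega$ is the kernel of
$$
\kappa:M\to(L/\kk)^{m+1},\qquad \kappa(u)=(\omega(T^iu))_{0\le i\le m}.
$$
The image $\mathcal E$ is free of rank $m'<m$.

For $\zeta\in\mathcal E$, let $\|\zeta\|$ be the largest order of a pole of its
components along a prime divisor of the normalized projective closure of the
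variety. Then $\|\zeta\|\ge1$ for $\zeta\ne0$, $\|\tau\zeta\|=q\|\zeta\|$, and
$\|\kappa(e_i)\|=O(\delta)$. Put $\mathcal E_\rho=\{\zeta:\|\zeta\|\le\rho\}$. The
space $\mathcal E_\rho/\tau\mathcal E_{\rho/q}$ embeds in
$\mathcal E/\tau\mathcal E$, whence $\dim_{\kk}\mathcal E_\rho\le m'(1+\log_q\rho)$
for $\rho\ge1$. The $m(n+1)$ elements $\kappa(\tau^je_i)$, $j\le n$, thus lie in a
space of dimension $m'n+O(\log\delta)$. They are dependent for some
$n=O(\log\delta)$. This gives $u_0\in M_\omega\setminus\Pol$ of degree
$O(\log\delta)$ in $\tau$. The $\tau$-space $N(u_0)\subset N$ generated by it is
spanned by $u_0,\ldots,\tau^{g-1}u_0$, and the coordinates of these vectors have
numerators and denominators of degree $O(\log\delta)$.

Now we define $U$. Choose a representative $N'\subset N$ of each of the finitely
many isomorphism classes of simple subspaces. The homomorphisms of $\tau$-spaces
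$N'\to N$ form a finite-dimensional space over the fixed field $\F(T)$ of
$\sigma$; let $\theta_l$ be a basis. Among the non-zero $T$-stable
$\kk\{\tau\}$-submodules of $N'\cap\overline M$ mapped into $\overline M$ by all
$\theta_l$, choose one of the least rank, say $M'$. Fix $0\ne\epsilon\in M'$. Let
$U$ consist of lifts to $M$ of all the $\theta_l(\epsilon)$, for all classes.

The space $N(u_0)$ contains a copy of some $N'$. So the linear system
$\sum c_l\theta_l(\epsilon)\in N(u_0)$ has a non-zero solution over $\F(T)$.
Expanding its coefficients in an $\F$-basis of $\kk$, we get equations over
$\F[T]$, of degree $O(\log\delta)$, in boundedly many unknowns. Cramer's rule
gives a non-zero solution in $\F[T]$ of degree $O(\log\delta)$. The corresponding
$\theta=\sum c_l\theta_l$ is injective. The module
$M'\cap\theta^{-1}(\overline{M_\omega})$ is $T$-stable, saturated in $M'$, and
contains a non-zero $\kk[T]$-multiple of $\epsilon$. By minimality of the rank it
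equals $M'$. Hence $0\ne\theta(\epsilon)\in\overline{M_\omega}$.
$\quad\blacksquare$

\section{ARITHMETIC PROPERTIES}

We use three facts about affine varieties over an algebraically closed field.

\begin{itemize}
\item[(a)] The sum of the degrees of the components of an intersection is at most
the product of the degrees. Linear projection does not increase the degree. An
irreducible variety of degree $\delta$ is the zero set of polynomials of degree
at most $\delta$. See \cite{He}.
\item[(b)] If $F$ vanishes at the common zeros of some polynomials in $n$
variables of degree at most $\delta$, where $\delta\ge3$, then $F^{\delta^n}$ lies
in the ideal they generate \cite{Kol}.
\item[(c)] On an irreducible variety of dimension $n$ and degree $\delta$, the
polynomials of degree at most $H$ span a space of dimension at most
$\delta\binom{H+n}n$ \cite{Ch}.
\end{itemize}

\subsection{\it Equations without Resonances}

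\begin{teo}
Let $M$ be a non-resonant admissible module with a basis $z,e_1,\ldots,e_m$. At
any place where the radii of convergence of all $e_i$ exceed $1$, the values
$w_i=e_i(1)$ are algebraically independent over $\kk$.
\end{teo}

{\it Proof}. The module $M'$ of Lemma 1(i) has the same rank and slopes as $M$,
and its values generate a field with the same perfect closure. So we may assume
that $M$ is regular and $m\ge1$, and use the notation of Section 2.3.

\medskip
{\it Step 1. Normalizations.} Let $K\subset\kk$ be a finite extension of $\FF(x)$
containing the coefficients of the $e_i$, the $u_i$ and the elements of $U$, as
well as those of the finitely many fixed identities between them used below. Such
a field exists by (\ref{rec}). Its completion is $\FF((\pi))$, where $\pi\in K$
and $\ord\pi=1$. Write $K=\FF(\xi)$, where $\xi$ is a finite tuple of elements of
non-negative order containing $\pi$.

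An element of a polynomial ring over $K$, or a finite family of them, has
\emph{size} at most $H$ if it can be written with numerators of degree at most $H$
in $\xi$ and the variables, and a common denominator of degree at most $H$ in
$\xi$, all over $\FF$. Sizes are subadditive for sums and products. A non-zero
$a\in K$ of size at most $H$ has $|\ord a|=O(H)$, since its polar divisor has
degree $O(H)$. With $d_n=\prod_{i<n}(\eta_n-\eta_i)$, the recursion (\ref{rec})
becomes
$$
d_nb_n=\sum_jA_j(d_{n-j}b_{n-j})^{q^j}\prod_{0<i<j}(\eta_n-\eta_i).
$$
Hence the $n$-th coefficient of each of our fixed series has size $O((n+1)q^n)$.

For $u=\sum a_nz^{q^n}\in M$ with coefficients in $K$, put
$$
\mathcal G_u(T)=\sum_{n\ge0}\frac{a_n}{T-\eta_n}\in\FF(T)((\pi)).
$$
On this field $\ord$ is the order in $\pi$. The map $\sigma$ fixes $T$, acts on
$\FF((\pi))$ as the $q$-th power, and multiplies $\ord$ by $q$. The series
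$\mathcal G_u$ obey (\ref{rules}) with $\omega(u)=u(1)$. Thus
$\mathcal G=(\mathcal G_{u_i})$ satisfies
\begin{equation}\label{frob2}
\sigma\mathcal G=\Phi\mathcal G+V(T,w).
\end{equation}
Replace all $u_i$ by $\tau^{j_0}u_i$ with $j_0$ large. Then $u_i\in\tau M$, and
neither the denominators used in deriving (\ref{frob2}) nor any of their images
under $\sigma^j$ vanish at $T=\eta$. So all these twists of (\ref{frob2}) remain
valid when $T=\eta$ is substituted in the series. Multiplying $e_i$ and $u_i$ by
constants, we may assume that the $w_i$, and all terms of the series
$\mathcal G_{u_i}$ and $(\sigma^j\mathcal G_{u_i})(\eta)$, have non-negative order.

The regularity of $M$ is used as follows. We have $\dim_{\kk}M/\tau M=m+1$. On the
other hand $\dim_{\kk}M/(T-\eta)M\le g+1$, because $\overline M$ is torsion-free of
rank $g$ over $\kk[T]$ and $\dim\Pol/(T-\eta)\Pol=1$. Hence
$$
\dim_{\kk}\tau M/(T-\eta)M\le g-m .
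$$
If $u=(T-\eta)u'$ with $u'=\sum a_n'z^{q^n}\in M$, then
$\mathcal G_u(\eta)=a_0'-u'(1)\in\kk[w]$. So there is a tuple $\gamma$ of $g-m$
components of $\mathcal G(\eta)$ whose span contains all the components modulo
$K[w]$. By induction from (\ref{frob2}),
\begin{equation}\label{spec}
(\sigma^j\mathcal G)(\eta)=\Psi_j(w,\gamma),
\end{equation}
where $\Psi_j\in K[W,Z]^g$ has size $O(q^j)$ and degree at most $1$ in
$Z=(Z_1,\ldots,Z_{g-m})$.

\medskip
{\it Step 2. Approximating varieties.} Let $B=\FF[\Xi,W,T,X]$ be a polynomial ring.
For $F\in B$ write $\ord F=\ord F(\xi,w,T,\mathcal G)\ge0$. Let a parameter $S$ tend
to infinity through an infinite set of integers. A quantity depending on $S$ is
\emph{moderate} if it is bounded by a fixed power of $S$. It is \emph{huge} if it
eventually exceeds every power of $S$; the value $\infty$ is allowed. From now on,
implied constants do not depend on $S$.

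Call a family of prime ideals $\pp=\pp_S\subset B$ \emph{close} if the degree of
the variety of $\pp$ is moderate and $\min_{F\in\pp}\ord F$ is huge. The zero ideal
is an example. Among all close families of constant dimension, on all infinite sets
of integers, fix one of the least dimension. We claim that for every $c$ there is
$c'$ such that, for large $S$,
\begin{equation}\label{liou}
F\notin\pp,\quad\deg F\le S^c\quad\Longrightarrow\quad\ord F\le S^{c'}.
\end{equation}
Otherwise, on an infinite subset there are $F\notin\pp$ of moderate degree and huge
order. By (a), the zero set of $(\pp,F)$ is defined by polynomials of moderate
degree and huge order. It is non-empty, since $\ord1=0$. Its components are moderate
in number and in degree. In the ideal of each component choose an element of the
least order. By (b), a moderate power of their product has huge order, and so one of
them has huge order. This gives a close family of smaller dimension, and
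(\ref{liou}) is proved.

In particular, polynomials of moderate degree and huge order belong to $\pp$ for
large $S$. Put $\qq=\pp\cap\FF[\Xi,W]$. Let $Y$ be its variety, and
$\delta=\max(2,\deg Y)$; this number is moderate. The prime ideal $\qq\cap\FF[\Xi]$
contains the ideal of relations of $\xi$. It is no larger, since otherwise it would
be maximal, whereas $\ord(\pi-c)\le1$ for $c\in\FF$. So $\FF(Y)\supset K$, and we
write $\dim Y=s+1$.

Suppose now that the $w_i$ are algebraically dependent. A relation between them lies
in $\qq$ for large $S$, and therefore
\begin{equation}\label{sm}
s<m .
\end{equation}
Let $L$ be a compositum of $\FF(Y)$ and $\kk$ over $K$. It is the function field of a
component of the fibre of $Y$ over $\xi$, which has degree at most $\delta$. Define
$\omega:M\to L$ by $\omega(z)=1$ and $\omega(e_i)=W_i\bmod\qq$.

We will need a sharper form of (\ref{liou}). Let $F\in\FF[\Xi,W]$ have degree at most
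$H$, with $H\ge1$ moderate, and suppose that its image in $L$ belongs to $\kk$. Then
for large $S$
\begin{equation}\label{liou2}
F\notin\qq\quad\Longrightarrow\quad\ord F\le\delta H .
\end{equation}
Indeed, $(\pi,F)$ maps $Y$ onto a dense subset of an irreducible plane curve $R=0$,
of degree at most $\delta H$ by (a). As $F\notin\qq$, we have $R(\pi,0)\ne0$, and so
$\ord R(\pi,0)\le\delta H$. The order of $R(\pi,F)\in\qq$ is huge, and $F$ divides
$R(\pi,F)-R(\pi,0)$. This proves (\ref{liou2}).

\medskip
{\it Step 3. We have $M_\omega=\Pol$ for large $S$.} Otherwise Lemma 3 gives, for
infinitely many $S$, an element
$$
y=\sum_{u\in U}c_u(T)u=\sum a_nz^{q^n}\in M_\omega\setminus\Pol,
\qquad\deg c_u=O(\log S).
$$
We apply Schneider's method in determinant form. All $u\in U$ satisfy a common
equation $\sum_{j=0}^bp_j(T)\tau^ju\in\Pol$ with $p_0\ne0$. The $c_u(T)$ commute with
this operator and do not raise the degrees of polynomials. Hence
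$\sum_jp_j(\eta_n)a_{n-j}^{q^j}=0$ for $n\ge n_0$, with $n_0$ independent of $S$.
Since $y\notin\Pol$, beyond a fixed index no $b$ consecutive coefficients $a_n$
vanish.

Put $I=\lceil c_1\log S\rceil$, $I'=(b+1)I$ and $J=c_2I$, where $c_1,c_2$ are large
integers. We choose $c_1$ so that $I\ge\deg c_u$ and $q^I\ge\delta S$. By the
assumption on the radii at a finite place, and by Lemma 1(ii) at an infinite one, for
large $c_2$ there is $c>0$ with
\begin{equation}\label{small}
\ord(a_n\eta_n^i)\ge cq^n\qquad(n\ge J,\ 0\le i<I'+I).
\end{equation}
The size of $a_n$ is $O((n+I)q^n)$. For $0\le i<I'+I$ consider
$$
\mu_i=\sum_{n\ge J}a_n\eta_n^i=(T^iy)(1)-\sum_{n<J}a_n\eta_n^i .
$$
Expressing $T^iy$ in the basis of $M$, we write $(T^iy)(1)$ as the value at $w$ of a
polynomial from $K[W]$ of size $q^{O(I)}$. So, for large $c_2$, $\mu_i$ is the value
of a polynomial of size $O(Jq^J)$. The image of this polynomial in $L$ lies in $\kk$,
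because $y\in M_\omega$.

Take any $I\times I$ minor of the matrix $(\mu_{i+j})_{0\le i<I',\,0\le j<I}$. It has
size $O(J^3q^J)$. Each term of its Cauchy--Binet expansion involves $I$ distinct
indices $n\ge J$, so by (\ref{small}) its order is at least $cq^{J+I-1}$. Since
$q^I\ge\delta S$, (\ref{liou2}) shows that its numerator lies in $\qq$. Thus all these
minors have huge order.

Now choose $n_1<\cdots<n_I$ in $[J,J+bI)$ with $a_{n_l}\ne0$, and put
$$
Q_l(T)=\prod_{\substack{J\le n<J+I'\\ n\ne n_l}}\frac{T-\eta_n}{\eta_{n_l}-\eta_n},
\qquad
\Theta=\det\Big(\sum_{n\ge J}a_nQ_l(\eta_n)\eta_n^j\Big)_{1\le l\le I,\ 0\le j<I}.
$$
The determinant $\Theta$ is a linear combination of the above minors with coefficients
of moderate size. Hence $\ord\Theta$ is huge.

On the other hand $\ord(\eta_n-\eta_{n'})\le Cq^{\min(n,n')}$ for $n\ne n'$. Together
with (\ref{small}), this shows that the $(l,j)$ entry differs from the integral element
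$a_{n_l}\eta_{n_l}^j$ by a term of order at least
$$
cq^{J+I'}-CI'q^{J+bI}\ge\tfrac12cSq^{J+bI}.
$$
The Vandermonde determinant $\det(a_{n_l}\eta_{n_l}^j)$ is a non-zero element of $K$ of
size $O(J^2q^{J+bI})$. Its order is smaller than the last bound. So $\ord\Theta$ equals
this order and is moderate, a contradiction.

\medskip
{\it Step 4. We have $\pp=\qq B$ for large $S$.} By (a), the prime ideal
$\pp\cap\FF[\Xi,W,T]$ is the radical of an ideal generated in moderate degree. The
order of a polynomial in $T$ over $\FF((\pi))$ is the least order of its coefficients.
Hence (\ref{liou}) gives $\pp\cap\FF[\Xi,W,T]=\qq[T]$.

If $\pp\ne\qq B$, it follows that $\pp$ generates a non-zero prime ideal of
$\FF(Y)(T)[X]$. Let $F\in\pp$ have moderate degree. By (\ref{frob2}), after clearing
denominators $\sigma F$ has moderate degree and order at least $q\ord F$, so it lies in
$\pp$. Such $F$ generate $\pp$ up to radical. Our prime ideal is therefore
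$\sigma$-stable, and so is its extension to $L(T)[X]$, which is non-zero and proper.
This contradicts Lemma 2 and Step 3.

\medskip
{\it Step 5. Comparison of dimensions.} Put $E=\delta S$. Choose $s+1$ of the variables
$\Xi,W$ that are algebraically independent on $Y$. Let $\mathcal V$ be the $\FF$-space
of polynomials of degree at most $E$ in these variables and in $T,X$. Then
$\dim\mathcal V\gg E^{s+g+2}$. By Step 4 and (\ref{liou}), every non-zero
$F\in\mathcal V$ has order $\nu\le S^{c'}$, where we may take $c'\ge1$. Define
$$
F_j=F^{(j)}\big(\xi^{q^j},w^{q^j},\eta,(\sigma^j\mathcal G)(\eta)\big)\in\FF((\pi)),
$$
where $F^{(j)}$ is $F$ with its coefficients raised to the power $q^j$. We claim that
there is $j$, independent of $F$, such that
\begin{equation}\label{eval}
q^j=O(E\log S),\qquad \ord F_j<q^j(\nu+1).
\end{equation}

Truncate the series $\mathcal G_{u_i}$ after $O(\log S)$ terms, so that all omitted
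coefficients have order at least $2S^{c'}$. Then $F(\xi,w,T,\mathcal G)$ is replaced by
a rational function of the same order $\nu$. It is a quotient of two polynomials over
$\FF((\pi))$ of degree at most $E'=O(E\log S)$.

Write such a polynomial as $R=\sum c_i(T)\pi^i$ with $c_i\in\FF[T]$. Then
$$
(\sigma^jR)(\eta)=\sum c_i^{(j)}(\eta)\pi^{iq^j}.
$$
If $c_i\ne0$, then $c_i^{(j)}(\eta)\ne0$ and $|\ord c_i^{(j)}(\eta)|\le CE'$. Let $j$ be
the least integer with $q^j>2CE'$. The first non-zero term of the sum then dominates, so
$|\ord(\sigma^jR)(\eta)-q^j\ord R|\le CE'$. The truncated version of $F_j$ therefore has
order less than $q^j(\nu+1)$. Restoring the omitted terms changes it by an element of
order at least $2q^jS^{c'}-O(E)$. This proves (\ref{eval}).

Substitute (\ref{spec}) into $F_j$, and multiply by the $E$-th power of a common
denominator of $\eta$ and $\Psi_j$. We obtain the value at $(\xi,w,\gamma)$ of a
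polynomial $F^*\in\FF[\Xi,W,Z]$. Its degree is $O(Eq^j)=O(E^2\log S)$ in $\Xi,W$, and at
most $E$ in $Z$. By (\ref{eval}) the value has moderate order, so $F^*\notin\qq[Z]$.
Thus the map $F\mapsto F^*\bmod\qq$, which is semilinear over the perfect field $\FF$,
is injective on $\mathcal V$. By (c),
$$
E^{s+g+2}\ll\delta\,(E^2\log S)^{s+1}E^{g-m},
$$
that is, $E^{m-s}\ll\delta(\log S)^{s+1}$. Since $E=\delta S$, this contradicts
(\ref{sm}). $\quad\blacksquare$

\medskip
The analogue of the theorems of Siegel--Shidlovskii and Beukers follows.

\begin{teo}
Let $y\in\Ser^r$ be a non-resonant solution of (\ref{sys}). Fix any place, and let
$\alpha\ne0$ be an element of $\kk$ in the disc of convergence of $y$. Then
$$
\trdeg_{\kk}\kk(y_1(\alpha),\ldots,y_r(\alpha))=
\trdeg_{\kk(z)}\kk(z,y_1(z),\ldots,y_r(z)).
$$
Moreover, if $F\in\kk[X_1,\ldots,X_r]$ and $F(y(\alpha))=0$, then there is
$Q\in\kk[z,X_1,\ldots,X_r]$ with $Q(z,y(z))=0$ and $Q(\alpha,X)=F(X)$.
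\end{teo}

{\it Proof}. The substitution $z\mapsto\alpha z$ commutes with all our operators, so we
may take $\alpha=1$. Let $z,e_1,\ldots,e_m$ be a basis of the module generated by $z$
and $y$. Then $\kk[z,y]=\kk[z,e]$. By Theorem 1 the $e_i(1)$ are algebraically
independent. So are the $e_i$ over $\kk(z)$, since a relation could be divided by a
power of $z-1$ and specialized. Both transcendence degrees therefore equal $m$, and the
kernel of evaluation at $1$ on $\kk[z,e]$ is generated by $z-1$. Thus
$F(y)=(z-1)R(z,y)$ for a polynomial $R$, and we take $Q=F-(z-1)R$.
$\quad\blacksquare$

\medskip
Values at several points $\alpha_i$ are covered by applying the theorem to the vectors
$y(\alpha_iz)$ together. These satisfy the same scalar equations modulo $\Pol$, so the
test (\ref{newton}) does not change.

\subsection{\it Resonant Equations}

Let $D_0=1$, $D_n=[n]D_{n-1}^q$, and let $e_C(z)=\sum z^{q^n}/D_n$ be the Carlitz
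exponential, for which $te_C=(x+\tau)e_C$. The pair $y_1=e_C(z)$, $y_2=e_C(z^q)$ solves
a system (\ref{sys}), because $ty_2=(x+\tau)^qy_2$. Its slopes are $1$ and $1/q$. These
two entire functions have orders of growth $1$ and $q$, so they are algebraically
independent over $\kk(z)$. Their values, however, are dependent at every $\alpha\in k$.
Thus the assumption in Theorem 2 cannot be dropped.

In this example the resonance disappears if the coefficients of $y_2$ are raised to the
power $q$. A similar operation is available in general, once the solution has been split
into suitable summands.

\begin{teo}
Let $y\in\Ser^r$ be any solution of (\ref{sys}), and let $0\ne\alpha\in\kk$. There is a
connected algebraic subgroup $\Gamma_\alpha\subset\mathbb G_a^r$ over $\kk$ with the
following property. At every place where $\alpha$ lies in the disc of convergence of
$y$, the Zariski closure of $y(\alpha)$ over $\kk$ is a coset of $\Gamma_\alpha$.

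In particular, the ideal of relations between the $y_i(\alpha)$ is generated by
polynomials $A(X)-c$, with $A$ additive and $c\in\kk$, and the transcendence degree of
these values does not depend on the place.
\end{teo}

{\it Proof}. Again take $\alpha=1$. The module $\Ser/\Pol$ over the principal ideal ring
$\mathcal R=\Lambda\{\tau\}$ is divisible. Indeed, $\tau$ is surjective on it, and an
equation whose operator has a non-zero constant term can be solved recursively. By Baer's
criterion this module is injective.

For $u=\sum a_nz^{q^n}$ and $j\in\mathbf Z$ put $u^{\langle j\rangle}=\sum a_n^{p^j}z^{q^n}$.
This operation is an additive bijection commuting with $\tau$, and
$(\varphi u)^{\langle j\rangle}=\varphi^{p^j}u^{\langle j\rangle}$ for $\varphi\in\Lambda$.
It preserves admissibility and multiplies slopes by $p^j$. Also
$u^{\langle j\rangle}(1)=u(1)^{p^j}$.

Let $\Sigma_j$ be the sum of all simple $\mathcal R$-submodules $N\subset\Ser/\Pol$ with
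$p^j\le\lambda(N)<p^{j+1}$. Choose an injective hull $\HH_0\subset\Ser/\Pol$ of
$\Sigma_0$. Then $\HH_j=\HH_0^{\langle j\rangle}$ is an injective hull of $\Sigma_j$. The
sum of the $\Sigma_j$ is direct, hence so is the sum of the $\HH_j$. The latter is
injective because $\mathcal R$ is Noetherian. Thus
$$
\Ser/\Pol=\HH'\oplus\bigoplus_{j\in\mathbf Z}\HH_j,
$$
where $\HH'$ has no simple submodule with $\lambda>0$.

Lift each projection of $y$ to $\Ser^r$. The lift solves (\ref{sys}) with another
polynomial $f$. Since slopes are positive, the projection to $\HH'$ is zero. We obtain a
finite sum
$$
y=f_0+\sum_jv_j^{\langle j\rangle},\qquad f_0\in\Pol^r,
$$
where the components of the $v_j$ lie in admissible modules and have their classes in
$\HH_0$.

Fix one infinite place, and compare it with any place as in the statement. For
$0\ne a\in\F[x]$, the vector $y(az)$ has a decomposition of the same kind, with
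$v_j(a^{p^{-j}}z)=a(t)^{p^{-j}}v_j$ instead of $v_j$. By Lemma 1(ii) we can choose $a$ so
that these series have radii greater than $1$ at both places. Together with $z$, their
components generate an admissible module whose image lies in $\HH_0$. Its slopes lie in
$[1,p)$, so it is non-resonant.

Let $z,e_1,\ldots,e_m$ be a basis of this module. For a suitable integer $n\ge0$ we get
$$
y(a)=c+A\big(e_1(1)^{1/p^n},\ldots,e_m(1)^{1/p^n}\big),
$$
where $c\in\kk^r$ and the additive map $A:\mathbb G_a^m\to\mathbb G_a^r$ are the same for
both places. By Theorem 1, the Zariski closure of $y(a)$ is $c+A(\mathbb G_a^m)$ at both
places.

Finally, (\ref{sys}) gives $y(a)=\psi(y(1))+c'$ with $c'\in\kk^r$, where $\psi$ is the
polynomial $a$ evaluated at the endomorphism $x+P(\tau)$ of $\mathbb G_a^r$. The linear
term of $\psi$ has the non-zero eigenvalues $a(x^{q^i})$, so $\psi$ is surjective with
finite kernel. The closure of $y(1)$ is therefore an irreducible component of
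$\psi^{-1}(c-c'+A(\mathbb G_a^m))$. At both places it is a coset of the identity component
of $\psi^{-1}(A(\mathbb G_a^m))$. The assertion about the ideal follows because
$\mathbb G_a^r/\Gamma_\alpha$ is a power of $\mathbb G_a$. $\quad\blacksquare$

\subsection{\it Special Functions}

Let $\phi$ be a $t$-module of dimension $r$ over $\kk$ \cite{A}. Thus $\phi_x$ is a matrix
polynomial in $\tau$ whose constant term is $x$ plus a nilpotent matrix. For large $h$ the
constant term of $\phi_\eta$ is $\eta$. Hence, for any $\beta\in\kk^r$, the components of
$\exp_\phi(\beta z)$ generate with $z$ a regular module. By Theorem 3 and projection, the
Zariski closure of $\exp_\phi(\beta)$ is a coset of an algebraic group, at every place
where these series have radii greater than $1$. For Drinfeld modules we obtain the
Lindemann--Weierstrass theorem at all places.

\begin{cor}
Let $\phi$ be a Drinfeld $\F[x]$-module over $\kk$, and fix any place. If
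$\alpha_1,\ldots,\alpha_n\in\kk$ lie in the disc of convergence of $\exp_\phi$ and are
linearly independent over ${\rm End}\,\phi$, then the values $\exp_\phi(\alpha_i)$ are
algebraically independent over $\kk$.
\end{cor}

{\it Proof}. By (\ref{newton}), the only slope of the functions $\exp_\phi(\alpha_iz)$ is
the inverse of the rank. By Theorem 1 it remains to show that they are independent over
$\kk\{\tau\}$ modulo $\Pol$. The $t$-motive of $\phi$, taken over $\kk(t)$, is a simple
$\tau$-space $N$ whose endomorphism ring is the fraction field of ${\rm End}\,\phi$
\cite{A}. If the map $N^n\to\Ser/\Pol$ defined by our functions had a kernel, the kernel
would contain a copy of $N$. Then $\exp_\phi\big(z\sum\beta_i\alpha_i\big)\in\Pol$ for some
$\beta_i\in{\rm End}\,\phi$, not all zero, and so $\sum\beta_i\alpha_i=0$.
$\quad\blacksquare$

\medskip
Thakur's function $y={}_rF_s(a_1,\ldots,a_r;b_1,\ldots,b_s;z)$ with positive integer
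parameters \cite{T} satisfies
$$
\Delta\prod_j(\Delta-[1-b_j])\,y=\prod_i(\Delta-[1-a_i])\,\tau y .
$$
For $r\le s$ the vector $(y,\Delta y,\ldots,\Delta^sy)$ solves a system (\ref{sys}) with the
single slope $s+1-r$. So Theorem 2 applies to any family of these functions with the same
$s-r$. In particular, $y(\alpha)$ is transcendental, at every place, for every algebraic
$\alpha\ne0$ in the disc of convergence.

We finish with the functions
$$
B_s(z)=\sum_{n\ge0}\frac{z^{q^n}}{D_n^s},\qquad \Delta^sB_s=\tau B_s .
$$
Here $B_1=e_C$, and $B_2$ is Carlitz's Bessel function $J_0$ up to constant rescalings. The
next statement contains, for odd $p$, the analogue of Siegel's theorem on $J_0$ and $J_0'$.

\begin{cor}
Fix any place. For each $s$ in a finite set of positive integers prime to $p$, let
$\alpha_{s1},\ldots,\alpha_{sn_s}\in\kk$ be linearly independent over $k$ and lie in the disc
of convergence of $B_s$. Then all the values $(\Delta^lB_s)(\alpha_{si})$, $0\le l<s$, are
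algebraically independent over $\kk$.
\end{cor}

{\it Proof}. The slopes are among the given $s$, so there is no resonance. Let
$\epsilon_{si}$ be the class of $B_s(\alpha_{si}z)$ in $\Ser/\Pol$. The module
$\kk[t]\epsilon_{si}$ is free over $\kk\{\tau\}$ with the basis $\Delta^l\epsilon_{si}$,
$l<s$. By Theorem 1 it suffices to prove that the $\epsilon_{si}$ are independent over
$\kk(t)$.

Take a shortest relation $\sum\varphi_{si}\epsilon_{si}=0$, with $\varphi_{s_0i_0}=1$.
Applying $(t-x)^{-s_0}\tau$ and subtracting, we get
$(t-x)^{s-s_0}\sigma\varphi_{si}=\varphi_{si}$. So only $s=s_0$ occurs, and
$\varphi_{s_0i}\in\F(t)$. The coefficient of $z^{q^n}$ for large $n$ now gives
$\sum_i\varphi_{s_0i}(x)\alpha_{s_0i}=0$, a contradiction. $\quad\blacksquare$

\medskip
For example, at an infinite place the sums $\sum_nD_n^{-s}$, $p\nmid s$, are algebraically
independent. The restriction on $s$ is necessary, since $B_{ps}(\alpha^p)=B_s(\alpha)^p$.

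\end{document}
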